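\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\pos}{\mathrm{pos}}
\newcommand{\eps}{\epsilon}

\title{Episode Matching Indexing Beyond the Set Disjointness Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An \emph{Episode Matching} index stores a string $S$ of length $n$ so that, for a query pattern $P$ of length $k$, it can find the shortest window of $S$ in which $P$ occurs as a subsequence. Bille et al.\ achieve query time $\tilde O(\tau)$ with space $O(n+(n/\tau)^k)$, and show that this is nearly optimal under the \emph{Strong $k$-Set Disjointness Conjecture}. We improve the tradeoff by an arbitrarily large polynomial factor. For all constants $C,\eps>0$, every sufficiently large constant $k$, and every $\tau$, we achieve the same query time with space $O(n+\tau^{1+\eps}+(n/\tau)^k/\tau^C)$.

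We prove the same bound for $k$-Set Disjointness on sets of total size $N$. In particular, space $O(N^{1+\eps})$ suffices for query time $T=O(N^{1-C/k})$, where the conjecture predicts space $\tilde\Omega(N^C)$. The conjecture is thus false even if its bound $(N/T)^k$ is weakened to $(N/T)^{ak}$, for any fixed $a>0$.

Both results follow from a deterministic data structure of almost linear size that computes many-way inner products of stored vectors in truly sublinear time.
\end{abstract}

\section{Introduction}

In the \emph{Episode Matching} problem of Das et al.~\cite{Das}, we look for a shortest substring of a text $S$ in which the letters of a pattern $P$ appear in order, not necessarily consecutively. We study the indexing version. The text $S$, of length $n$, and the pattern length $k$ are known in advance, and the patterns arrive as queries.

\subsection{Episode Matching Indexing}

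Bille, G{\o}rtz, Mozes, Steiner and Weimann~\cite{BGMSW} gave an index with space $O(n+(n/\tau)^k)$ and query time $O(k\tau\log\log n)$. It stores the answer for every pattern whose letters all occur more than $\tau$ times. For any other pattern it tries each occurrence of a rare letter. They also proved that, under the Strong $k$-Set Disjointness Conjecture, query time $O(n^\delta)$ with $\delta\le1/2$ requires space $n^{k-k\delta-o(1)}$. This suggests that the table of answers cannot be compressed. In Section~\ref{sec:index} we show that it can.

\begin{theorem}\label{thm:episode}
For all $C,\eps>0$ there is a $k_0$ such that the following holds for every constant $k\ge k_0$. For any $1\le\tau\le n$, there is a data structure of size
\[
O\left(n+\tau^{1+\eps}+\frac{(n/\tau)^k}{\tau^{C}}\right)
\]
that answers Episode Matching queries of length $k$ in $O(\tau\log n)$ time.
\end{theorem}

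For large $k$, this is polynomially below the conditional lower bound of~\cite{BGMSW} at every $\delta\in(0,1/2]$. Our method also handles patterns of non-constant length, as long as they can be written with $O(\log n)$ bits.

\begin{theorem}\label{thm:short}
For all $C,\eps>0$ there is a $\gamma>0$ such that the following holds. If the alphabet size $\sigma\ge2$ satisfies $\sigma\le n^\gamma$ and $\sigma^k\le n^C$, then $S$ can be preprocessed in $O(n^{1+\eps})$ time and space so that Episode Matching queries of length $k$ take $O(n^{1-\gamma})$ time.
\end{theorem}

\subsection{Set Disjointness}

In $k$-Set Disjointness we store sets of total size $N$, and a query asks whether $k$ of them have a common element. Tabulating the answers for the large sets gives query time $T$ and space $O(N+(N/T)^k)$. Goldstein, Kopelowitz, Lewenstein and Porat~\cite{GKLP} conjectured that this is optimal. The conjecture has since been used as evidence for the optimality of string indexes~\cite{BGMSW} and of representations of conjunctive queries~\cite{DK}. We show that it is far from true.

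\begin{theorem}\label{thm:sets}
For all $C,\eps>0$ there is a $k_0$ such that the following holds for every constant $k\ge k_0$. For any $1\le\tau\le N$, sets of total size $N$ can be stored in space $O(N+\tau^{1+\eps}+(N/\tau)^k/\tau^C)$ so that the size of the intersection of any $k$ of them can be found in $O(\tau\log N)$ time.
\end{theorem}

\begin{corollary}\label{cor:linear}
For all $C,\eps>0$ and every sufficiently large constant $k$, there is a data structure for $k$-Set Disjointness with space and construction time $O(N^{1+\eps})$ and query time $O(N^{1-C/k})$. The same holds for Episode Matching indexing, with $n$ in place of $N$.
\end{corollary}

With almost linear space, the query exponent therefore drops from $1-1/k$ to $1-\omega(1)/k$ as $k$ grows. Taking $C=3/a$ and $\eps=1$ shows that there is no $a>0$ for which a space lower bound of $\tilde\Omega((N/T)^{ak})$ holds for all large $k$.

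All of these results rest on the following theorem, which we prove in Section~\ref{sec:core}. Note that its exponent $\gamma$ does not depend on $k$.

\begin{theorem}\label{thm:core}
For all $c\ge1$ and $\eps>0$ there is a $\gamma>0$ such that the following holds. Let $A_1,\dots,A_k$ be binary matrices with $D$ columns each, where $k\le c\log D$. Suppose that $A_i$ has $m_i\le D^\gamma$ rows and that $m_1\cdots m_k\le D^c$. Then the matrices can be preprocessed in $O(D^{1+\eps})$ time and space so that the following query takes $O(D^{1-\gamma})$ time: given one row index for each matrix, count the columns in which all $k$ rows have a $1$, and report the first such column.
\end{theorem}

All our data structures are deterministic, and all bounds are worst case. The results have clear limits. The constants $k_0$ and $1/\gamma$ are enormous, so we obtain nothing for small values such as $k=3$. We do not determine the optimal tradeoff, and we do not improve the quadratic bound for Episode Matching without preprocessing.

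\medskip\noindent
{\bf Related work.}
Cohen and Porat~\cite{CP} gave a linear-space index for intersecting two sets. Recently, Alman and Vassilevska Williams~\cite{AV}, building on an identity of Sch\"onhage~\cite{Sch}, showed that the product of an $m\times D$ and a $D\times m$ matrix with $m\ge D^{18}$ can be preprocessed in $O(m^2/D^{0.063})$ time so that any entry is available in $O(D^{0.437})$ time. Smith~\cite{Smith} refuted the conjectured tradeoff for reporting the intersection of two sets, saving a factor of up to $N^{1/99}$. He also reports a refutation by Tomar of the case $k=2$ of the disjointness conjecture, for a range of small query times. We therefore do not claim the first counterexample to the conjecture. Our contribution is that for large $k$ the conjectured exponent is wrong by an unbounded factor.

We owe to~\cite{AV} the idea of writing an answer as a few stored values, each shared by many queries, plus a correction of low rank. The same idea underlies~\cite{Smith}. Both constructions have two sides. Applied to the two halves of a $k$-wise query, they keep a vector for every possible half, so their size is at least the square root of the number of queries. Fast algorithms for $k$-wise products were found in~\cite{ALPPW,Fischer}. They compute all answers together, whereas we cannot afford to write the answers down.

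Online Orthogonal Vectors, with $D$ vectors of dimension $c\log D$, is a special case of Theorem~\ref{thm:core} in which every matrix has two rows. For that case, almost linear space and sublinear query time were known, with much better exponents than ours~\cite{Chan,AJW,GGKS}. Those bounds need logarithmic dimension, while our matrices may have polynomially many unrelated rows. The special case also shows that a $\gamma$ independent of $c$ would refute the low-dimensional Orthogonal Vectors Hypothesis.

\section{Preliminaries}

We write $[k]=\{1,\dots,k\}$, and logarithms are binary. Strings are indexed from $1$, and $S[a..b]$ denotes $S[a]\cdots S[b]$. An \emph{alignment} of $P$ in $S$ is an increasing sequence of positions of $S$ that spells $P$. We use the word RAM with words of logarithmic length, and measure space in words. We assume throughout that $\eps\le1$.

\begin{definition}[$k$-Set Disjointness]
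Store a family of sets of total size $N$ so that, given the names of $k$ of the sets, one can decide whether their intersection is empty.
\end{definition}

\begin{conjecture}[Strong $k$-Set Disjointness Conjecture~\cite{GKLP}]
Query time $T$ for $k$-Set Disjointness requires space $\tilde\Omega((N/T)^k)$.
\end{conjecture}

We compute in a prime field $\F$ whose order is $1$ modulo a large constant power of two, which is fixed in Section~\ref{sec:iterate}. For each power of two $q$ that we use, $\F$ then has a primitive $q$th root of unity $\omega$. Every function $y:\Z_q^M\to\F$ has a unique Fourier expansion
\[
y(\lambda)=\sum_{e\in\{0,\dots,q-1\}^M} y_e\,\omega^{\langle e,\lambda\rangle}.
\]
We view this as a polynomial in $\omega^{\lambda_1},\dots,\omega^{\lambda_M}$, and call its total degree the \emph{degree} of $y$. Reducing nonnegative exponents modulo $q$ does not increase them. So any polynomial of total degree $\Delta$ in these quantities defines a function of degree at most $\Delta$.

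\section{Many-Way Inner Products}\label{sec:core}

This section proves Theorem~\ref{thm:core}. We give an identity that splits the answer into two kinds of terms. Terms of the first kind can be evaluated in sublinear time from a few small tables. Terms of the second kind are answers to new instances of the same problem, with more columns but with shorter queries. We recurse on those until the queries are short enough to tabulate. Different levels of the recursion shorten the queries by different amounts. These amounts form a divergent series, so a constant number of levels suffices.

\subsection{A Code with Low-Degree Interference}

We need to superpose many messages in one array so that each of them can be read back up to an error of low degree. The following construction is a variant of the bounded matching vector codes of Dvir, Gopalan and Yekhanin~\cite{DGY}.

\begin{lemma}\label{lem:code}
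Let $4\le b\le q$ be powers of two, and let $\ell$ be a positive multiple of $q$. Put $B=4^b$, $M=b\ell/q$ and $\Lambda=\Z_q^M$. There are sets $\cT,\cA,\Pi$ with
\[
|\cT|=2^\ell,\qquad |\cA|=q^{B\ell-M},\qquad |\Pi|=|\cA|\,|\Lambda|^2,
\]
a map $\pos:\cT\times\cA\times\Lambda\to\Pi$, and linear maps $E_t:\F^\Lambda\to\F^\Pi$ for $t\in\cT$, such that for all $t\in\cT$, $\alpha\in\cA$ and $y\in\F^\Lambda$:
\begin{enumerate}
\item[(a)] the map $\pos(t,\cdot,\cdot)$ is injective;
\item[(b)] $E_t(y)(\pos(t,\alpha,\lambda))=y(\lambda)$ for all $\lambda$;
\item[(c)] for $t'\ne t$, the function $\lambda\mapsto E_{t'}(y)(\pos(t,\alpha,\lambda))$ has degree at most $2\ell$.
\end{enumerate}
The set $\cT$ depends only on $b$ and $\ell$.
\end{lemma}

\begin{proof}
A word in $[B]^\ell$ agrees in more than $\ell/b$ places with at most $2^\ell B^{\ell-\ell/b}=B^\ell/2^\ell$ words. So we can greedily choose a set $\cT$ of $2^\ell$ words, any two of which agree in at most $\ell/b$ places.

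Split $[\ell]$ into $M$ intervals $Q_1,\dots,Q_M$ of size $h=q/b$, and let $\Gamma=\Z_q^{[\ell]\times[B]}$. For $t\in\cT$, $i\in[M]$ and $\alpha\in\Gamma$, put
\[
\mathrm{sum}_{t,i}(\alpha)=\sum_{j\in Q_i}\alpha(j,t_j).
\]
For fixed $t$, these $M$ sums involve disjoint coordinates, so they all vanish on exactly $q^{B\ell-M}$ elements of $\Gamma$. We identify these elements with $\cA=\Z_q^{B\ell-M}$ by dropping one coordinate from each sum.

For $\lambda\in\Lambda$, let $\lambda t\in\Gamma$ have the value $\lambda_i$ at $(j,t_j)$ for all $i\in[M]$ and $j\in Q_i$, and zero elsewhere. Define $\Pi=\Lambda\times\Gamma$ and $\pos(t,\alpha,\lambda)=(\lambda,\alpha+\lambda t)$. This gives (a).

Write each Fourier exponent as $e_i=e_i'+he_i''$ with $0\le e_i'<h$ and $0\le e_i''<b$. For $(\lambda,\alpha')\in\Pi$, define
\[
E_t(y)(\lambda,\alpha')=\sum_e y_e\prod_{i=1}^M\omega^{\,e_i'\lambda_i+e_i''\,\mathrm{sum}_{t,i}(\alpha')}.
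\]
If $t$ and $t'$ agree in $a_i$ places of $Q_i$, then
\[
\mathrm{sum}_{t',i}(\alpha+\lambda t)=\mathrm{sum}_{t',i}(\alpha)+a_i\lambda_i.
\]
For $t'=t$ the right side is $h\lambda_i$, which gives (b). For $t'\ne t$, the term indexed by $e$ becomes a constant times a monomial of degree
\[
\sum_i(e_i'+e_i''a_i)\le Mh+b\cdot\ell/b=2\ell.
\]
This gives (c).
\end{proof}

We use Lemma~\ref{lem:code} twice, with the same $b$ and $\ell$, where $\ell$ is a multiple of $q^2$. The first copy has modulus $q$. The second has modulus $q^2$, and we mark its objects with primes. The next lemma relates a key $(t,\alpha,\beta)\in\cT\times\cA\times\cA'$ to positions in $\Pi\times\Pi'$, which have a shorter description.

\begin{lemma}\label{lem:pair}
Let $L=\log q$ and assume $q\ge 8bL$. Then
\begin{equation}\label{eq:save}
\log|\Pi\times\Pi'|\le\log|\cT\times\cA\times\cA'|-\ell/2.
\end{equation}
Moreover, there are weights $\psi:\Lambda'\to\F$, a linear map $x\mapsto\hat x$ from $\F^{\cT\times\cA}$ to $\F^{\Pi\times\Pi'}$, and a linear map $y\mapsto\check y$ from $\F^{\cA'\times\Lambda}$ to $\F^{\Pi\times\Pi'}$ with the following properties. For any key $(t,\alpha,\beta)$, write $\pi_\lambda=\pos(t,\alpha,\lambda)$ and $\pi'_\mu=\pos'(t,\beta,\mu)$. Then
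\begin{enumerate}
\item[(a)] for every $\lambda\in\Lambda$, we have $x(t,\alpha)=\sum_{\mu\in\Lambda'}\psi(\mu)\,\hat x(\pi_\lambda,\pi'_\mu)$;
\item[(b)] for every $\mu\in\Lambda'$, the function $\lambda\mapsto y(\beta,\lambda)-\check y(\pi_\lambda,\pi'_\mu)$ has degree at most $2\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\log|\Lambda|=b\ell L/q\le\ell/8$ and $\log|\Lambda'|=2b\ell L/q^2\le\ell/8$. Together with the sizes in Lemma~\ref{lem:code}, this gives~\eqref{eq:save}.

Let $\chi$ be the monomial on $\Lambda'$ in which every exponent is $q^2-1$. Its degree is $b\ell(1-q^{-2})>2\ell$. Put $\psi(\mu)=(|\Lambda'|\chi(\mu))^{-1}$, so that summing a function against $\psi$ extracts its coefficient of $\chi$. Put $\phi_t=E'_t(\chi)$. By Lemma~\ref{lem:code}(b) and (c),
\begin{equation}\label{eq:select}
\sum_\mu\psi(\mu)\,\phi_{t'}(\pi'_\mu)=
\begin{cases}1&\text{if }t'=t,\\0&\text{otherwise.}\end{cases}
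\end{equation}
Define
\[
\hat x(\pi,\pi')=\sum_{\pos(t',\alpha',\lambda')=\pi}\phi_{t'}(\pi')\,x(t',\alpha'),
\qquad
\check y(\pi,\pi')=\sum_{\pos'(t',\beta',\mu')=\pi'}E_{t'}\bigl(y(\beta',\cdot)\bigr)(\pi).
\]
Each sum ranges over all triples that are mapped to the given position. By Lemma~\ref{lem:code}(a), it has at most one term for each $t'$.

In (a), equation~\eqref{eq:select} removes all terms with $t'\ne t$ and leaves $x(t,\alpha)$. In (b), the triples in the sum do not depend on $\lambda$. The term with $t'=t$ equals $y(\beta,\lambda)$ by Lemma~\ref{lem:code}(b). Every other term has degree at most $2\ell$ by Lemma~\ref{lem:code}(c).
\end{proof}

\subsection{One Level of the Recursion}

Let $H$ be a growing parameter, which bounds the number of bits in a query. In the rest of Section~\ref{sec:core}, $\tilde O$ hides factors polynomial in $H$. Fix a power of two $g\ge2$, and set
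\[
\theta=1/g,\qquad b=512g,\qquad B=4^b,\qquad \kappa=\frac{\theta^2}{32B}.
\]

\begin{definition}
A \emph{table} of \emph{length} $a\ge1$ is a function $Z:\{0,1\}^a\times[D]\to\F$. We call its arguments the \emph{key} and the \emph{column}. An \emph{instance} is a list of tables $Z_1,Z_2,\dots$ with the same $D$. A query gives a key $z_i$ for each table and asks for
\[
f=\sum_{s\in[D]}\prod_i Z_i(z_i;s).
\]
In a \emph{$(w,\delta)$-instance}, the lengths sum to at most $wH$, each length is at most $\delta H$, and $D$ is a power of two with $2^{\theta H}\le D\le2^{O(H)}$. A class of instances has \emph{cost} $(\zeta,\gamma)$ if each of them can be preprocessed in $\tilde O(D2^{\zeta H})$ time and space so that queries take $\tilde O(D2^{-\gamma H})$ time.
\end{definition}

\begin{lemma}\label{lem:level}
There is an absolute constant $c_0\ge1$ with the following property. Let $q\ge2$ and $\delta\le\theta^2/8$ be constant powers of two, let $L=\log q$, and assume $q\ge8bL$. Let $w\ge\theta$ and $\zeta\ge c_0\theta$, and put
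\[
w'=\min\left\{1,\ w+\frac{\kappa}{2bL}\right\}.
\]
If $(w,4\delta)$-instances have cost $(\zeta,\,2/q)$, then $(w',\delta)$-instances have cost $(\zeta+1/q,\ \kappa/(qL))$.
\end{lemma}

The rest of this subsection proves Lemma~\ref{lem:level}. Consider a $(w',\delta)$-instance. We may assume that $H$ is large. We may also assume that the total length exceeds $\theta H$, since otherwise the hypothesis applies directly.

\medskip\noindent
{\bf Constructing the blocks.}
Two tables can be merged by concatenating their keys and multiplying their entries. Merge greedily into \emph{blocks} whose lengths lie in $[\delta H,2\delta H)$, with at most one shorter block left over. Let $u=\theta^2/(8\delta)$, which is a positive integer. The number of blocks of length at least $\delta H$ is at least
\[
\frac{\theta-\delta}{2\delta}\ge\frac{\theta}{4\delta}=2gu.
\]
Arrange $2gu$ of them in pairs $(X_{ij},Y_{ij})$, for $i\in[g]$ and $j\in[u]$. The paired blocks have total length at most $4gu\delta H=\theta H/2$.

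Distribute the unpaired blocks greedily among $g$ lists, each of total length at most $H/g+2\delta H\le2\theta H$. For a given query, let $Z_i(s)$ denote the product of the entries in column $s$ of the blocks in list $i$.

\medskip\noindent
{\bf Splitting the keys and columns.}
Let $\ell$ be the largest multiple of $q^2$ that is at most $\delta H/(2BL)$. For large $H$ it is at least half this bound, so
\begin{equation}\label{eq:ul}
\kappa H/L\le u\ell\le2\kappa H/L.
\end{equation}
We use Lemma~\ref{lem:pair} with these values of $b,q,\ell$. Both $\log|\cT\times\cA|$ and $\log|\cA'|$ are integers bounded by $2B\ell L\le\delta H$. So we can read a prefix of the key of $X_{ij}$ as $(t_{ij},\alpha_{ij})\in\cT\times\cA$, and a prefix of the key of $Y_{ij}$ as $\beta_{ij}\in\cA'$. The remaining bits of these two keys are \emph{passive}. Every table derived from a block keeps the block's passive bits in its key, and we omit them from the notation.

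Let $G=\Lambda^u=\Z_q^v$, where $v=bu\ell/q$. From~\eqref{eq:ul}, $4gb\kappa\le1$ and $q\ge2gL$, we get
\begin{equation}\label{eq:sizes}
v\ge\frac{\kappa H}{qL},\qquad
|G|=2^{vL}\le2^{H/(2gq)},\qquad
|\Lambda'|^{gu}=2^{2gLv/q}\le2^v.
\end{equation}
In particular $|G|$ divides $D$. We write a column as $s=(r,\lambda)$, with $r\in[D/|G|]$ and $\lambda=(\lambda_1,\dots,\lambda_u)\in\Lambda^u$.

\medskip\noindent
{\bf Expanding the answer.}
Fix a query, and define
\[
V_i(\beta_1,\dots,\beta_u;r,\lambda)=Z_i(r,\lambda)\prod_{j=1}^uY_{ij}(\beta_j;r,\lambda).
\]
The answer is
\[
f=\sum_{r,\lambda}\ \prod_{i,j}X_{ij}(t_{ij},\alpha_{ij};r,\lambda)\ \prod_iV_i(\beta_{i1},\dots,\beta_{iu};r,\lambda).
\]
For $\mu=(\mu_{ij})\in(\Lambda')^{gu}$, write
\[
\pi_{ij}=\pos(t_{ij},\alpha_{ij},\lambda_j),\qquad \pi'_{ij}=\pos'(t_{ij},\beta_{ij},\mu_{ij}).
\]
Let $\hat X_{ij}$ be obtained by applying $x\mapsto\hat x$ to each column of $X_{ij}$. In column $(r,\lambda)$, Lemma~\ref{lem:pair}(a) at the point $\lambda_j$ gives
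\begin{equation}\label{eq:x}
X_{ij}(t_{ij},\alpha_{ij};r,\lambda)=\sum_{\mu_{ij}}\psi(\mu_{ij})\,\hat X_{ij}(\pi_{ij},\pi'_{ij};r,\lambda).
\end{equation}

Now fix $\mu$. By Lemma~\ref{lem:pair}(b), the restriction map $y\mapsto y(\beta_{ij},\cdot)$ is a sum $U_{ij}+J_{ij}$ of two linear maps from $\F^{\cA'\times\Lambda}$ to $\F^\Lambda$. The first is given by $(U_{ij}y)(\lambda_j)=\check y(\pi_{ij},\pi'_{ij})$. The second produces only functions of degree at most $2\ell$.

For fixed $r$, the function $V_i(\cdot\,;r,\cdot)$ lies in the $u$th tensor power of $\F^{\cA'\times\Lambda}$. Restricting it to $(\beta_{i1},\dots,\beta_{iu})$ amounts to applying $\bigotimes_j(U_{ij}+J_{ij})$. For $I\subseteq[g]\times[u]$, let $V_i^{\mu,I}(r,\cdot)\in\F^G$ be the result of applying $U_{ij}$ in the factors with $(i,j)\in I$ and $J_{ij}$ in the other factors. Substituting~\eqref{eq:x} and then expanding the tensor products gives
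\begin{equation}\label{eq:expand}
f=\sum_\mu\Bigl(\prod_{i,j}\psi(\mu_{ij})\Bigr)\sum_If_{\mu,I},
\qquad
f_{\mu,I}=\sum_{r,\lambda}\ \prod_{i,j}\hat X_{ij}(\pi_{ij},\pi'_{ij};r,\lambda)\ \prod_iV_i^{\mu,I}(r,\lambda).
\end{equation}
There are $2^{gu}=O(1)$ sets $I$. We call $I$ \emph{small} if $|I|\le u/b$, and \emph{large} otherwise.

\medskip\noindent
{\bf Small sets $I$.}
Consider the degree of $V_i^{\mu,I}(r,\cdot)$ as a function on $\Z_q^v$. A factor $J_{ij}$ contributes at most $2\ell$. A factor $U_{ij}$ contributes at most $M(q-1)<b\ell$, since no function on $\Lambda$ has larger degree. So the degrees of these $g$ functions sum to at most
\[
2gu\ell+|I|b\ell\le4gu\ell=dv,\qquad\text{where } d=q/128.
\]

For every $\mu$, every small $I$ and every $r$, we store the following.
\begin{itemize}
\item For each $i$, the coefficients of $V_i^{\mu,I}(r,\cdot)$. They depend on the query only through the keys of list $i$ and of the paired blocks, which have at most $3\theta H$ bits in total. We store them for every value of these keys.
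\item For each nonnegative integer vector $e$ with $e_1+\dots+e_v\le dv$, the \emph{moment}
\[
\sum_{\lambda\in G}\omega^{\langle e,\lambda\rangle}\prod_{i,j}\hat X_{ij}(\pi_{ij},\pi'_{ij};r,\lambda).
\]
It depends on the query only through the keys of the paired blocks. We store it for every value of these keys.
\end{itemize}
To obtain the contribution of $r$ to $f_{\mu,I}$, the query multiplies the $g$ stored polynomials formally, without reducing exponents. It then takes the inner product of the resulting coefficients with the moments.

Every polynomial in this computation has $v$ variables and total degree at most $dv$. Group its monomials by the vector $(\lfloor e_1/d\rfloor,\dots,\lfloor e_v/d\rfloor)$. The entries of this vector sum to at most $v$, so there are at most $\binom{2v}{v}\le4^v$ groups. In particular, each stored list has at most $(4d)^v\le|G|$ entries.

Each group is a monomial times a polynomial of degree less than $d$ in every variable. Two groups can be multiplied in $\tilde O((2d)^v)$ time, by evaluation and interpolation at the $2d$th roots of unity, one variable at a time. A product of two polynomials therefore takes time
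\[
\tilde O\bigl(16^v(2d)^v\bigr)=\tilde O\bigl((q/4)^v\bigr).
\]
By~\eqref{eq:sizes}, the total time over all $\mu$, all small $I$ and all $r$ is
\begin{equation}\label{eq:small}
\tilde O\left(2^v\cdot\frac D{q^v}\cdot(q/4)^v\right)=\tilde O(D2^{-v})\le\tilde O\bigl(D2^{-\kappa H/(qL)}\bigr).
\end{equation}

\medskip\noindent
{\bf Large sets $I$.}
Fix $\mu$, a large $I$, and $\lambda\in G$. We show that the corresponding sum over $r$ in~\eqref{eq:expand} is a query to a $(w,4\delta)$-instance.

Take the map used for the pair $(i,j)$, either $U_{ij}$ or $J_{ij}$. Write its output at $\lambda_j$ as
\[
\sum_{\beta\in\cA',\ \nu\in\Lambda}K_{ij}(\beta,\nu)\,y(\beta,\nu).
\]
The coefficients $K_{ij}$ depend on the query only through $(t_{ij},\alpha_{ij},\beta_{ij})$. For $(i,j)\in I$ the output is $\check y(\pi_{ij},\pi'_{ij})$, so they depend on the query only through $(\pi_{ij},\pi'_{ij})$. By the definition of $V_i$,
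\[
V_i^{\mu,I}(r,\lambda)=\sum_{\nu^i\in G}Z_i(r,\nu^i)\prod_{j=1}^u\ \sum_{\beta\in\cA'}K_{ij}(\beta,\nu^i_j)\,Y_{ij}(\beta;r,\nu^i).
\]
Hence the sum over $r$ is the answer to a query in the following instance, whose columns are the $D|G|^{g-1}$ tuples $(r,\nu^1,\dots,\nu^g)$.
\begin{itemize}
\item Each unpaired block remains a table with the same key. A block in list $i$ takes its entry from the old column $(r,\nu^i)$.
\item Each pair $(i,j)$ becomes one table, with entry
\[
\hat X_{ij}(\pi_{ij},\pi'_{ij};r,\lambda)\sum_{\beta\in\cA'}K_{ij}(\beta,\nu^i_j)\,Y_{ij}(\beta;r,\nu^i).
\]
Apart from the passive bits, its key is $(\pi_{ij},\pi'_{ij})$ if $(i,j)\in I$, and $(t_{ij},\alpha_{ij},\beta_{ij})$ otherwise.
\end{itemize}
Each entry is determined by its key and column, so the instance can be built before the query is known. Every table has length at most $4\delta H$. By~\eqref{eq:save} and~\eqref{eq:ul}, the total length has dropped by at least
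\[
|I|\cdot\frac\ell2\ge\frac{u\ell}{2b}\ge\frac{\kappa H}{2bL}.
\]
So this is a $(w,4\delta)$-instance. We build the assumed data structure for it, for every $\mu$, every large $I$ and every $\lambda$.

\medskip\noindent
{\bf Analysis.}
By~\eqref{eq:sizes}, there are $O(|G|^2)$ new instances. Together they have $O(D|G|^{g+1})=O(D2^{H/q})$ columns. Preprocessing them takes $\tilde O(D2^{(\zeta+1/q)H})$ time and space. Querying all of them takes time
\[
\tilde O\bigl(D2^{H/q}\cdot2^{-2H/q}\bigr)=\tilde O\bigl(D2^{-H/q}\bigr).
\]
Their keys are computed from the stored list $\cT$ in time polynomial in $H$ per instance. This is within the same bound, because $|G|^2\le2^{H/q}$ and $D\ge2^{\theta H}\ge2^{2H/q}$. Adding~\eqref{eq:small} gives the claimed query time.

It remains to account for writing down the tables. Each of the sets $[B]^\ell$, $\cT$, $\cA$, $\cA'$, $\Lambda$, $\Lambda'$, $\Pi$ and $\Pi'$ has at most $2^{2\delta H}$ elements, so a product of $gu$ of them has at most $2^{\theta H/4}$. Direct evaluation of the formulas above therefore produces the two codes in $2^{O(\theta H)}$ time, the stored coefficients and moments in $D2^{O(\theta H)}$ time, and each new instance in $2^{O(\theta H)}$ time per column. The constants in these exponents are absolute, and we let $c_0$ exceed all of them. This proves Lemma~\ref{lem:level}.

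\subsection{Combining the Levels}\label{sec:iterate}

\begin{lemma}\label{lem:all}
For every power of two $\theta\le1/2$ there are $\delta,\gamma>0$ such that $(1,\delta)$-instances have cost $((c_0+1)\theta,\gamma)$.
\end{lemma}

\begin{proof}
Let $q_0\ge2$ be a power of two such that $q\ge8b\log q$ for all $q\ge q_0$. In particular, $2/q_0\le\theta$. Put $L_i=\log q_i$, and let $q_{i+1}$ be the least power of two that is at least $2q_iL_i/\kappa$. Define
\[
\delta_i=\frac{\theta^2}{2\cdot4^i},\qquad
w_i=\min\Bigl\{1,\ \theta+\sum_{j<i}\frac{\kappa}{2bL_j}\Bigr\},\qquad
\zeta_i=c_0\theta+\sum_{j<i}\frac1{q_j}.
\]
We claim that $(w_i,\delta_i)$-instances have cost $(\zeta_i,2/q_i)$. For $i=0$ we tabulate the at most $2^{\theta H}$ answers. A lookup is fast enough because $D\ge2^{\theta H}$. The step from $i$ to $i+1$ is Lemma~\ref{lem:level} with $q=q_i$ and $\delta=\delta_{i+1}$, since $\kappa/(q_iL_i)\ge2/q_{i+1}$.

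The numbers $q_i$ at least double at each step, so $\zeta_i\le c_0\theta+2/q_0\le(c_0+1)\theta$. Moreover,
\[
L_{i+1}\le L_i+\log L_i+\log(4/\kappa).
\]
The increments are $O(\sqrt{L_i})$, which gives $L_i=O(i^2)$. They are therefore $O(\log i)$, which gives $L_i=O(i\log i)$. Hence $\sum_i1/L_i$ diverges, and $w_{i^*}=1$ for some $i^*$ that depends only on $\theta$. Take $\delta=\delta_{i^*}$ and $\gamma=2/q_{i^*}$. All the roots of unity that we used exist if $|\F|\equiv1\pmod{q_{i^*}^2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
We first handle counting. We may assume that $D$ is large and, by adding zero columns, a power of two. Let $H=2c\log D$. Choose $\theta$ with $2c(c_0+1)\theta\le\eps/2$, so that in particular $D\ge2^{\theta H}$. Let $\delta$ and $\gamma'$ be the constants from Lemma~\ref{lem:all}.

View $A_i$ as a table of length at most $\log m_i+1$. The lengths sum to at most $c\log D+k\le H$, and each is at most $\delta H$ if $\gamma\le\delta$. By the prime number theorem for arithmetic progressions, there is a prime $p\equiv1\pmod{q_{i^*}^2}$ with $D<p\le2D$. We find it with a sieve and find the roots of unity by exhaustive search, in $\tilde O(D)$ time. The count lies between $0$ and $D$, so it is determined by its value in $\F=\F_p$. Lemma~\ref{lem:all} now gives preprocessing time and space $\tilde O(D^{1+\eps/2})$ and query time $\tilde O(D^{1-2c\gamma'})$. This proves the counting statement with $\gamma=\min\{\delta,\gamma',\eps/2\}$.

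To report the first column as well, cut the columns into consecutive buckets of size $\lceil\sqrt D\rceil$, padding the last one. Build the counting structure for each bucket, with $2c$ in place of $c$, and let $\gamma_1\le1/2$ be its exponent. A query counts in every bucket and scans the first bucket whose count is positive. This takes $O(D^{1-\gamma_1/2}+k\sqrt D)$ time, so the theorem holds with $\gamma=\gamma_1/2$.
\end{proof}

\section{Episode Matching Indexing}\label{sec:index}

We store the sorted list of occurrences of every letter of $S$. This takes $O(n)$ space. It lets us match any part of a pattern greedily, forwards or backwards from a given position, in $O(k\log n)$ time.

\subsection{One Class of Patterns}

A \emph{class} is a set of patterns of the form $\Sigma_1\times\dots\times\Sigma_k$, where each $\Sigma_i$ is a set of letters.

\begin{lemma}\label{lem:class}
For all $c\ge1$ and $\eps>0$ there is a $\gamma>0$ such that the following holds. Consider a class, a nonempty set $I\subseteq[k]$, and a number $\rho$ such that
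\begin{itemize}
\item $|\Sigma_i|=1$ for $i\notin I$, $|\Sigma_i|\le\rho^\gamma$ for $i\in I$, and $\prod_i|\Sigma_i|\le\rho^c$;
\item at most $\rho$ positions of $S$ hold a letter of $\bigcup_{i\in I}\Sigma_i$.
\end{itemize}
Then in $O(k\rho^{1+\eps}\log n)$ time we can build a data structure of size $O(k\rho^{1+\eps})$ that answers Episode Matching queries from the class in $O(k^2\rho^{1-\gamma}\log n)$ time.
\end{lemma}

\begin{proof}
We may assume that $\rho$ is large. Let $\gamma_0$ be given by Theorem~\ref{thm:core} for $c$ and $\eps/2$. Put
\[
\eta=\min\{\gamma_0/2,\eps/4\},\qquad h_0=2c/\gamma_0+2,\qquad\gamma=\eta/h_0,\qquad W=\lfloor\rho^\gamma\rfloor.
\]
Let $R$ be the sorted list of the positions in the second condition. All patterns of the class share the same prefix before index $\min I$ and the same suffix after index $\max I$.

Partition the indices from $\min I$ to $\max I$ into intervals $Q_1,\dots,Q_h$ as follows. Let $Q_1=\{\min I\}$. Close each later interval as soon as the product of its $|\Sigma_i|$ reaches $\rho^{\gamma_0/2}$, or when it reaches $\max I$. Then every interval ends at an index in $I$, every such product is at most $\rho^{\gamma_0}$, and $h\le h_0$.

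Fix an optimal alignment of the query $P$. It sends the last index of each $Q_j$ to some position $r_j\in R$. Call a tuple $r_1<\dots<r_h$ of positions in $R$ \emph{narrow} if it lies within $W$ consecutive elements of $R$. We run the following two procedures and return the shorter window found. Each procedure reports only windows that contain $P$ as a subsequence.

\begin{itemize}
\item Case 1: the optimal tuple is not narrow. Mark every $W$th element of $R$. The optimal window then contains a marked position $x$. For every marked $x$ and every split $P=P'P''$ with $P'$ nonempty, match $P'$ greedily backwards from $x$ and $P''$ greedily forwards from $x+1$. For the split induced by the optimal alignment, the resulting window lies inside the optimal one. The total time is $O(k^2(\rho/W)\log n)$.

\item Case 2: the optimal tuple is narrow. Create a column for every narrow tuple. Its \emph{window} is obtained from $S[r_1..r_h]$ by matching the common prefix greedily backwards from $r_1-1$ and the common suffix greedily forwards from $r_h+1$. Discard the column if either match fails. Sort the columns by the length of their windows. There are at most $\rho W^h\le\rho^{1+\eta}$ columns, and we pad with zero columns to $D=\lceil\rho^{1+\eta}\rceil$.

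The matrix $A_j$ has a row for every possible value of $P[Q_j]$. An entry of $A_1$ is $1$ if $P[\min I]=S[r_1]$. For $j\ge2$, an entry of $A_j$ is $1$ if $P[Q_j]$ is a subsequence of $S[r_{j-1}+1..r_j]$. If all rows selected by $P$ have a $1$ in some column, then the window of that column contains $P$. The optimal tuple gives such a column, and its window is optimal. So the first such column gives the answer.

We find this column with Theorem~\ref{thm:core}. The space is $O(D^{1+\eps/2})=O(\rho^{1+\eps})$ and the query time is $O(D^{1-\gamma_0})=O(\rho^{1-\gamma_0/2})$. During construction, each matrix entry is computed in $O(k\log n)$ time.\qedhere
\end{itemize}
\end{proof}

To prove Theorem~\ref{thm:short}, let every $\Sigma_i$ be the whole alphabet, and take $I=[k]$ and $\rho=n$. Since $k=O(\log n)$, the logarithmic factors are absorbed by applying Lemma~\ref{lem:class} with $\eps/2$ and then halving $\gamma$.

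\subsection{The Tradeoff}\label{sec:tradeoff}

We next prove Theorem~\ref{thm:episode}. Let $\gamma$ be given by Lemma~\ref{lem:class} for $c=C+3$ and $\eps/2$. Put $\eta=(C+2)/k$, and choose $k_0$ so that $\eta\le\min\{\gamma/2,\eps/8\}$ for all $k\ge k_0$. If $\tau$ is bounded by a constant, the table of~\cite{BGMSW} already meets the claimed bound. So we assume that $\tau$ is large.

\medskip\noindent
{\bf Data structure.}
Call a letter \emph{rare} if it occurs at most $\tau$ times, \emph{heavy} if it occurs more than $\tau^{1+\eta}$ times, and \emph{light} otherwise. There are at most $n/\tau$ light letters. Partition them into groups of $\lceil\tau^\eta\rceil$ letters, of which the last may be smaller. Every heavy letter forms a group of its own. There are at most $1+2n/\tau^{1+\eta}$ groups. Each $k$-tuple of groups is a class, so the number of classes is
\begin{equation}\label{eq:classes}
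O\left(1+\frac{(n/\tau)^k}{\tau^{C+2}}\right).
\end{equation}

A class made only of heavy letters contains one pattern, and we store its answer. For any other class, let $I$ be the set of indices that have a light group, and let $\rho=2k\tau^{1+2\eta}$. The letters of these groups occur at most $\rho$ times in total. For large $\tau$, every group has at most $2\tau^\eta\le\rho^\gamma$ letters, and the class has at most $2^k\tau^{C+2}\le\rho^{C+3}$ patterns. So we can build the structure of Lemma~\ref{lem:class} for the class.

\medskip\noindent
{\bf Queries.}
If $P$ contains a rare letter, we proceed as in~\cite{BGMSW}. We align that letter with each of its occurrences and extend greedily in both directions, in $O(\tau\log n)$ time overall. Otherwise we find the class of $P$ and use the answer or the structure stored for it.

\medskip\noindent
{\bf Analysis.}
Since $2\eta\le\gamma$, a query to a class takes $O(\rho^{1-\gamma}\log n)=O(\tau\log n)$ time. Since $2\eta\le\eps/4$, a class takes $O(\rho^{1+\eps/2})=O(\tau^{1+\eps})$ space. Multiplying by~\eqref{eq:classes} and adding the occurrence lists proves Theorem~\ref{thm:episode}.

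\subsection{Set Disjointness}

The proof of Theorem~\ref{thm:sets} uses the same grouping, with sets in place of letters and their sizes in place of occurrence counts. We now take $\gamma$ from Theorem~\ref{thm:core}, again for $c=C+3$ and $\eps/2$, and we store every set as a sorted list.

If a query includes a rare set, we look up each of its elements in the other sets, in $O(\tau\log N)$ time overall. For bounded $\tau$ we tabulate all remaining answers. For large $\tau$, we store the answer for each class made only of heavy sets.

In any other class, choose one light group. The union of its sets has at most $\rho=2k\tau^{1+2\eta}$ elements, and it contains the intersection for every query in the class. We use these elements as columns, padded to $D=\lceil\rho\rceil$. The rows of $A_i$ are the indicator vectors, on these columns, of the sets in the $i$th group. By Theorem~\ref{thm:core}, the class takes $O(\tau^{1+\eps})$ space and returns the size of the intersection in $O(\tau)$ time. The bound~\eqref{eq:classes} on the number of classes completes the proof of Theorem~\ref{thm:sets}.

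Finally, we prove Corollary~\ref{cor:linear}. Put $C_1=C+1$. Use the construction above with $2C_1$ in place of $C$, with $\eps/2$ in place of $\eps$, and with $\tau=N^{1-C_1/k}$. For $k\ge2C_1$ we have
\[
(1-C_1/k)(1+\eta)\ge(1-C_1/k)(1+2C_1/k)\ge1,
\]
so $\tau^{1+\eta}\ge N$. Hence there are no heavy sets, and there are only $O(1)$ classes. The space and construction time are $O(N^{1+\eps/2}\log N)=O(N^{1+\eps})$, and the query time is $O(\tau\log N)=O(N^{1-C/k})$. The same choice of parameters in Section~\ref{sec:tradeoff} gives the statement for Episode Matching.

\end{document}
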